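\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Ip}{Im}

\begin{document}

\title[Arnold's example with a fixed perturbation]{On Arnold's example of diffusion with a fixed perturbation via exponentially small homoclinic splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold's 1964 example of diffusion has two parameters: the distance $\e$ to an integrable system and an auxiliary parameter $\mu$. His proof needs $\mu$ to be exponentially small in $\e$, and removing this restriction is a long-standing problem. We show that, for every fixed small $\mu\neq0$ and all $\e>0$ outside a countable set, the example has orbits whose action follows any prescribed itinerary, bounded or not.

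The proof does not compute the exponentially small splitting matrix. By continuing the invariant manifolds up to the complex singularities of the separatrix, we show that they never coincide. If a torus with irrational frequency still blocks the drift, its homoclinic orbits must solve a cohomological equation. These orbits have Gevrey-2 dependence on the frequency, which the small divisors of that equation allow for only countably many parameters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Arnold diffusion is the drift of the actions of a nearly integrable Hamiltonian system over a distance which does not shrink with the perturbation. It is expected to be typical with more than two degrees of freedom. For analytic systems it is hard to establish, because the effects which produce it are exponentially small.

The first example, due to Arnold \cite{Ar}, is
\begin{equation}\label{arnold}
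H=\frac12(p^2+I^2)+\e(\cos q-1)\big(1+\mu(\sin\p+\cos t)\big),\qquad (q,\p,t)\in\TT^3,
\end{equation}
where $\TT=\R/2\pi\Z$. For each $\omega\in\R$, the torus $\mathcal T_\omega=\{p=q=0,\ I=\omega\}$ is invariant. Arnold proved that, given $0<I_-<I_+$ and $\e>0$, some orbit goes from $I<I_-$ to $I>I_+$ if $\mu>0$ is small enough. The parameter $\mu$ is there to justify first order perturbation theory. The first order splitting of the invariant manifolds of $\mathcal T_\omega$ has size $\mu e^{-c/\sqrt\e}$, while the error is $\OO(\mu^2)$. Thus the argument requires $\mu$ to be exponentially small in $\e$.

\subsection{Diffusion for $\mu$ independent of $\e$}

In this paper we keep $\mu$ fixed and let $\e$ be arbitrarily small. Throughout, countable means at most countable.

\begin{theorem}\label{T:1}
There exists $\mu_0>0$ with the following property. If $0<|\mu|<\mu_0$, then for all $\e>0$ outside a countable set the system \eqref{arnold} satisfies:
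\begin{enumerate}
\item For any $\omega_-,\omega_+\in\R$, some orbit is asymptotic to $\mathcal T_{\omega_\pm}$ as $t\to\pm\infty$.
\item For any sequences $I_k\in\R$ and $\delta_k>0$, $k\in\Z$, there are an orbit and increasing times $t_k$ such that $|I(t_k)-I_k|<\delta_k$ for all $k$.
\end{enumerate}
Likewise, for every $\e>0$, both statements hold for all $\mu\in(-\mu_0,\mu_0)$ outside a countable set.
\end{theorem}

Three points clarify the scope of this result.
\begin{enumerate}
\item {\it One small parameter}: for fixed $\mu$, \eqref{arnold} has the form $H_0+\e H_1$, with $H_0$ strictly convex and $H_1$ a fixed trigonometric polynomial. This is the a priori stable setting, in which any drift of order one takes an exponentially long time \cite{Ne}. We know of no earlier system of this form for which such a drift has been proved with $\e$ arbitrarily small.
\item {\it The exceptional set}: if the actions are restricted to a compact interval, the exceptional set of $\e$ can be taken closed in $(0,\infty)$. Diffusion then holds on an open dense set of full measure. We expect the exceptional set to be empty, but we do not prove it.
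\item {\it Limitations}: we give no upper bound for the diffusion time. Like Arnold, we use that all the tori $\mathcal T_\omega$ survive the perturbation.
\end{enumerate}

We now compare the theorem with earlier work. Bessi \cite{Be} recovered Arnold's result variationally, with time estimates, and Zhang \cite{Zh} extended such estimates to more degrees of freedom. Fontich and Mart\'in \cite{FM} built diffusing analytic perturbations of general integrable systems. In these constructions the perturbation is adapted to its own size. In the a priori unstable and a priori chaotic settings the hyperbolicity is fixed in advance, and there is a general theory \cite{CY,DLS,Tr}, which includes analytic genericity \cite{CL,GT}. For a priori stable systems, generic diffusion is known in classes of finite smoothness \cite{BKZ,Ch,KZ}. None of these results applies to \eqref{arnold} with $\mu$ fixed and $\e\to0$.

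The problem of dispensing with the exponentially small parameter is discussed in \cite{Lo,LMS}. The usual approach is to estimate the splitting. Sauzin \cite{Sa} obtained exponentially small upper bounds for a generalized Arnold model. Lower bounds are known for special frequencies and perturbations with infinitely many harmonics \cite{DGJS,LMS}, and for systems with three time scales \cite{GGM,BB}; see \cite{Gu} for recent splitting asymptotics. For \eqref{arnold}, Sim\'o and Valls \cite{SV} studied the case $\mu=\e$ formally and numerically. Baldom\'a, Seara and Moreno \cite{BSM} analyzed forced pendula motivated by its resonant tori. The difficulty is that the dominant harmonics of the splitting appear only at high order in $\mu$ and depend on the arithmetic of $\omega$, while a drifting orbit has to cross every frequency in an interval.

\subsection{Main structural result: the blocking tori}

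Theorem \ref{T:1} follows at once from the next statement. The sign of $\mu$ is irrelevant, since it is reversed by translating $\p$ and $t$ by $\pi$.

\begin{theorem}\label{T:main}
There exist $\mu_0>0$ and a relatively closed set $\mathcal B\subset\R\times(0,\infty)\times(0,\mu_0)$ such that:
\begin{enumerate}
\item If $J$ is an interval and $(\omega,\e,\mu)\notin\mathcal B$ for all $\omega\in J$, then statements (1) and (2) of Theorem \ref{T:1} hold for $\omega_\pm,I_k\in J$.
\item The intersection of $\mathcal B$ with each plane $\mu=\mathrm{const}$, and with each plane $\e=\mathrm{const}$, is countable.
\end{enumerate}
\end{theorem}

The set $\mathcal B$ is specified in Definition \ref{D:block}.

\subsection{Exponentially small splitting without asymptotic formulas}

We start from the work of Gomide, Guardia, Seara and Zeng \cite{GGSZ} on breathers of Klein-Gordon equations, and take two ideas from it. The first, which goes back to Lazutkin \cite{La}, is to continue the invariant manifolds until the distance to the poles of the separatrix is comparable to the period of the fast oscillation. There the splitting is no longer exponentially small. (For Arnold's model such a continuation is used in \cite{Sa}.) The second is that an obstruction which cannot be computed is still generically nonzero, if it is analytic in the parameters and a Melnikov integral detects it somewhere. Our argument has four steps.
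\begin{enumerate}
\item The first idea shows that the invariant manifolds of $\mathcal T_\omega$ never coincide.
\item The second shows that, for each $\omega$, a symmetric homoclinic orbit is transverse except for isolated $\e$. This is not enough. The exceptions may form curves in the $(\omega,\e)$ plane, and a single bad $\omega$ could stop the drift.
\item At a bad irrational $\omega$ we use homoclinic orbits with two bumps. If these are degenerate too, then the one-bump orbits solve the cohomological equation for the expansion rate of $\mathcal T_\omega$.
\item If bad parameters accumulate along a curve at the frequency $\omega_*$, Gevrey regularity makes this equation solvable up to $\OO(e^{-cn^2})$ at the convergents $m/n$ of $\omega_*$. A positivity argument shows that the obstruction there is at least $e^{-Cn}$.
\end{enumerate}
Steps (3) and (4) are the new ones; the use of resonant Fourier coefficients in (4) is in the spirit of Poincar\'e's nonintegrability argument. Drifting orbits are obtained by gluing actions, as in \cite{Be,BB}, together with Wa\.zewski's retraction principle \cite{Wa}.

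\medskip
\noindent{\bf Structure of the paper.} Section \ref{S:desc} states the intermediate results and deduces Theorem \ref{T:main}(2) from them. Sections \ref{S:man} and \ref{S:split} study the invariant manifolds in real and complex domains. Section \ref{S:glue} analyzes long passages near the tori, and Section \ref{S:shadow} uses them to prove Theorem \ref{T:main}(1). Sections \ref{S:rigid} and \ref{S:floq} contain the proofs behind steps (3) and (4).

\section{Description of the proof of Theorem \ref{T:main}}\label{S:desc}

After translating the angles, the last factor in \eqref{arnold} becomes
\[
g(\theta)=1-\mu f(\theta),\qquad f(\theta)=\cos\p+\cos t,\qquad \theta=(\p,t).
\]
Put $\eta=\e^{-1/2}$, and let a prime denote the derivative with respect to $s=t/\eta$. The equations of motion are
\begin{equation}\label{EL}
q''=V_q,\qquad \p''=V_\p,\qquad t'=\eta,\qquad\text{where } V=(1-\cos q)g(\p,t).
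\end{equation}
They are reversible under $(q,\theta,s)\mapsto(-q,-\theta,-s)$. The frequency vector of $\mathcal T_\omega$ is $\nu=(\nu_1,\nu_2)=(\eta\omega,\eta)$. For $\mu=0$, the separatrix $q^h(s)=4\arctan e^s$ satisfies
\begin{equation}\label{sep}
(q^h)'=2\sech s,\qquad \cos q^h=1-2\sech^2s,\qquad \sin q^h=-2\sinh s\,\sech^2s.
\end{equation}
The constant $\mu_0$ is absolute and will be decreased finitely many times. We write $e_1=(1,0)$.

A smooth function is of Gevrey class $G^2$ if, locally, its derivatives of order $k$ are bounded by $C^{k+1}k!^2$. This class is closed under products, differentiation and composition, and the inverse and implicit function theorems hold in it \cite{Ko}.

\subsection{The invariant manifolds and their splitting}

\begin{theorem}[Manifolds]\label{T:man}
Let $|\mu|<\mu_0$ and $\theta,\nu\in\R^2$. Equation \eqref{EL}, with $\eta=\nu_2$, has a solution on $s\le0$ with $q(0)=\pi$ and angles $\theta+\nu s+\zeta(s)e_1$, $\zeta(0)=0$, with the following properties. All constants in the estimates are absolute.
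\begin{enumerate}
\item There are a number $\zeta_\infty$ and a solution $y$ of $y''=g(\theta+\nu s+\zeta_\infty e_1)y$ such that $y(0)=4+\OO(\mu)$ and
\begin{gather*}
|q-q^h|+|q'-(q^h)'|\le C|\mu|e^{0.9s},\qquad |\zeta-\zeta_\infty|+|\zeta'|\le C|\mu|e^{1.8s},\\
|q-y|+|q'-y'|\le Ce^{2.7s}.
\end{gather*}
\item The quantities $\zeta_\infty$, $y(0)$, $y'(0)$ and
\[
S(\theta)=\int_{-\infty}^0\Big(\frac12q'^2+\frac12\zeta'^2+V\Big)ds
\]
are periodic and analytic in $\theta$, and $G^2$ in $(\theta,\nu,\mu)$. Also $|\pa_\p\zeta_\infty|\le\frac12$.
\item For $\nu=(\eta\omega,\eta)$ with $\omega$ fixed, $S$ is analytic in $(\theta,\eta,\mu)$, $\eta>0$.
\item The splitting potential $\Sigma(\theta)=S(\theta)+S(-\theta)$ satisfies, in $C^2(\TT^2)$,
\[
\Sigma=8-\mu\big(M(\nu_1)\cos\p+M(\nu_2)\cos t\big)+\OO(\mu^2),\qquad M(x)=\frac{2\pi x}{\sinh(\pi x/2)}.
\]
\end{enumerate}
\end{theorem}

Analyticity in $\omega$ is not claimed. Since $\Sigma$ is even, $\theta=0$ is a critical point, and
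\begin{equation}\label{D}
D:=\det\pa_\theta^2\Sigma(0)=\mu^2M(\nu_1)M(\nu_2)+\OO(\mu^3).
\end{equation}
For fixed $\mu$ and large $\nu$ these expansions give no lower bound. The next theorem has no such restriction.

\begin{theorem}[Splitting]\label{T:split}
For all $0<\mu<\mu_0$ and $\nu\in\R^2$, the function $\Sigma$ is not constant.
\end{theorem}

From now on $\eta>0$, angles are lifted to $\R$, and solutions $x=(q,\p)$ are parameterized so that $t=\eta s$. Let $x^u(s;\theta)$ and $y^u(s;\theta)$ be the functions of Theorem \ref{T:man} in this parameterization. Thus $x^u$ lies on the unstable manifold of $\mathcal T_\omega$ and ends at $(\pi,\p)$ at time $t/\eta$. By reversibility,
\[
x^s(s;\theta)=-x^u(-s;-\theta)
\]
starts at $(-\pi,\p)$ at that time and lies on the stable manifold. Put $y^s(s;\theta)=y^u(-s;-\theta)$. The two orbits are asymptotic to $(0,\alpha^{u}+\nu_1s)$ and $(0,\alpha^{s}+\nu_1s)$, where
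\[
\alpha^u(\theta)=\p-\omega t+\zeta_\infty(\theta),\qquad \alpha^s(\theta)=-\alpha^u(-\theta).
\]
By Theorem \ref{T:man}(2), $\theta\mapsto(\alpha^u,t)$ is a diffeomorphism of $\R^2$.

Let $E=\frac12|x'|^2-V$ and $\ell(\theta)=\eta(\omega\p-\frac12\omega^2t)$. The first variation formula gives
\begin{equation}\label{var}
d\big(S(\theta)+\ell(\theta)\big)=(\p'd\p-E\,ds)\big|_{x^u},\qquad
d\big(S(-\theta)-\ell(\theta)\big)=-(\p'd\p-E\,ds)\big|_{x^s},
\end{equation}
with $\p'$ and $E$ evaluated at the finite endpoint. At a critical point of $\Sigma$ the values of $\p'$ and $E$ agree, and hence so do those of $q'>0$. The two half-orbits then form a homoclinic orbit.

The functions $y^{u}$ and $y^s$ solve the Hill equation
\begin{equation}\label{hill}
y''=g(\alpha+\nu_1s,\eta s)\,y
\end{equation}
with $\alpha=\alpha^{u}$ and $\alpha=\alpha^s$. The interval $[0.9,1.1]$ is forward invariant for the Riccati equation $\gamma'=g-\gamma^2$. Hence \eqref{hill} has a unique solution $y_\alpha$ which decays at $-\infty$ and has $y_\alpha(0)=1$, and it satisfies $0.9\le y_\alpha'/y_\alpha\le1.1$. Define
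\[
X(\theta)=\log y^u(0;\theta),\qquad \Lambda_j(\alpha)=\log y_\alpha(2\pi j/\eta),\quad j\in\Z.
\]
Then $y^u=e^Xy_{\alpha^u}$. Both $X$ and $\Lambda_j$ are $G^2$ in their arguments and in $(\omega,\eta,\mu)$. Indeed, they are obtained from the data in Theorem \ref{T:man}(2) by solving \eqref{hill} over a finite time. The function $\Lambda_j$ is $2\pi$-periodic, and
\begin{equation}\label{cocycle}
\Lambda_{i+j}(\alpha)=\Lambda_i(\alpha)+\Lambda_j(\alpha+2\pi i\omega),\qquad i,j\in\Z.
\end{equation}
For $l\in\Z^2$ put $\rho_l=2\pi(l_1-\omega l_2)$. Translating an orbit by $2\pi l$ gives
\begin{equation}\label{transl}
\alpha^{u,s}(\theta+2\pi l)=\alpha^{u,s}(\theta)+\rho_l,\qquad
X(\theta+2\pi l)=X(\theta)-\Lambda_{l_2}\big(\alpha^u(\theta)+\rho_l\big).
\end{equation}

\subsection{Long passages and blocking tori}

Given $\theta^\pm=(\p^\pm,t^\pm)$, write
\[
s^\pm=t^\pm/\eta,\qquad T=s^+-s^-,\qquad s_*=\tfrac12(s^-+s^+),\qquad \Delta=\alpha^u(\theta^+)-\alpha^s(\theta^-).
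\]
With $y^s=y^s(\cdot;\theta^-)$ and $y^u=y^u(\cdot;\theta^+)$, let $W=\big(y^s(y^u)'-(y^s)'y^u\big)(s_*)$.

\begin{theorem}[Gluing]\label{T:glue}
There is $T_0$ such that, for $T>T_0$, equation \eqref{EL} has a solution from $(-\pi,\theta^-)$ to $(\pi,\theta^+)$ with $q'(s^\pm)>0$. It depends smoothly on $(\theta^\pm,\eta,\mu)$, and is equivariant under simultaneous translation of $\theta^\pm$ by $2\pi\Z^2$. Write its action as
\[
A(\theta^-,\theta^+):=\int_{s^-}^{s^+}\Big(\frac12|x'|^2+V\Big)ds=\ell(\theta^+-\theta^-)+S(-\theta^-)+S(\theta^+)+R(\theta^-,\theta^+).
\]
For fixed $(\omega,\eta,\mu)$ the remainder $R$ has the following properties.
\begin{enumerate}
\item $\nabla R\to0$ as $T\to\infty$, uniformly for bounded $\Delta$.
\item If $|\Delta|\le1$ and $T$ is large, then $ce^{-1.1T}\le W\le Ce^{-0.9T}$ and
\[
\frac{\Delta^2}{4T}-Ce^{-1.3T}\le R-W\le\frac{\Delta^2}{T}+Ce^{-1.3T}.
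\]
\end{enumerate}
\end{theorem}

The action $A$ does not depend on $\omega$, but its decomposition does. Two-bump homoclinic orbits arise as critical points of
\[
\Sigma^{(2)}(\theta^-,\theta^+)=\Sigma(\theta^-)+\Sigma(\theta^+)+R(\theta^-,\theta^+),\qquad T>T_0.
\]

\begin{definition}\label{D:block}
A \emph{well} of a function $F$ is a bounded open set $U$, with closure in the domain of $F$, such that $\min_{\overline U}F<\min_{\pa U}F$. The triple $(\omega,\e,\mu)$ is \emph{blocking} if $D=0$ and none of $\Sigma$, $-\Sigma$, $\Sigma^{(2)}$ has a well. We denote by $\mathcal B$ the set of blocking triples.
\end{definition}

Wells persist under uniformly small perturbations, so $\mathcal B$ is relatively closed.

\subsection{The cohomological equation and its obstruction}

\begin{prop}\label{P:rigid}
Let $(\omega,\e,\mu)\in\mathcal B$ with $\omega$ irrational. There are a function $b:\R\to\R$ and a residual set $\mathcal R\subset\R$, invariant under translation by every $\rho_l$, such that:
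\begin{enumerate}
\item For each $\alpha$, some minimum point $\theta$ of $\Sigma$ has $\alpha^u(\theta)=\alpha$ and $X(\theta)=b(\alpha)$.
\item $b$ is continuous at every point of $\mathcal R$.
\item For each $l\in\Z^2$, the function $b(\alpha-\rho_l)-b(\alpha)-\Lambda_{l_2}(\alpha)$ is constant on $\mathcal R$.
\end{enumerate}
\end{prop}

\begin{prop}\label{P:floq}
For each compact subset of $\R\times(0,\infty)\times(0,\mu_0)$ there is $C$ such that, if $(\omega,\eta,\mu)$ lies in that set and $\omega=m/n$ in lowest terms, with $n\ge1$, then $\sup_\alpha|\pa_\alpha\Lambda_n|\ge e^{-Cn}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T:main}(2)]
Fix one of the parameters $\eta,\mu$ and call the other one $\lambda$. Suppose that uncountably many pairs $(\omega,\lambda)$ are blocking.

\smallskip
\noindent{\it Step 1: a curve of parameters.} For each $\omega$, the function $D$ is analytic in $\lambda$. By \eqref{D} it is not identically zero: let $\mu\to0$ if $\lambda=\mu$, and let $\eta\to0$, using $M(0)=4$, if $\lambda=\eta$. So every blocking pair lies in one of the sets
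\[
\{\pa_\lambda^kD=0,\ \pa_\lambda^{k+1}D\ne0\},\qquad k\ge0.
\]
These sets are covered by countably many $G^2$ graphs $\lambda=h(\omega)$ over open intervals. One of the graphs is therefore blocking for an uncountable set $\Omega$ of irrational $\omega$. We substitute $\lambda=h(\omega)$ everywhere; all our functions remain $G^2$.

\smallskip
\noindent{\it Step 2: a family of homoclinic arcs.} Write $\Sigma$ and $X$ in the coordinates $(\alpha,t)=(\alpha^u,t)$. For $\omega\in\Omega$, none of the analytic functions $\Sigma(\alpha,\cdot)$ is constant. Otherwise, by \eqref{transl}, $\Sigma$ would take a single value on a dense family of lines, against Theorem \ref{T:split}. Hence every minimum point lies in one of the sets
\[
\{(\alpha,t,\omega):\ \pa_t^k\Sigma=0,\ \pa_t^{k+1}\Sigma\ne0\},\qquad k\ge1.
\]
Cover these sets by countably many $G^2$ graphs $t=\tau_i(\alpha,\omega)$ over open rectangles, and put $B_i(\alpha,\omega)=X(\alpha,\tau_i(\alpha,\omega),\omega)$.

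Let $\omega\in\Omega$, and take $b$ and $\mathcal R$ from Proposition \ref{P:rigid}. For each $\alpha$ we have $b(\alpha)=B_i(\alpha,\omega)$ for some $i$. By Baire's theorem, a single $i$ works on a dense subset of some open interval $\mathcal I$, which we take with rational endpoints and length less than $2\pi$. By continuity, $b=B_i(\cdot,\omega)$ on $\mathcal R\cap\mathcal I$.

After passing to an uncountable subset of $\Omega$, neither $B=B_i$ nor $\mathcal I$ depends on $\omega$. On the open set where $\alpha$ and $\alpha-\rho_l$ lie in $\mathcal I$, consider the $G^2$ function
\[
\Phi_l(\alpha,\omega)=\pa_\alpha B(\alpha-\rho_l,\omega)-\pa_\alpha B(\alpha,\omega)-\pa_\alpha\Lambda_{l_2}(\alpha,\omega).
\]
By Proposition \ref{P:rigid}(3) and the density of $\mathcal R$, it vanishes for $\omega\in\Omega$.

\smallskip
\noindent{\it Step 3: flatness.} Let $\omega_*\in\Omega$ be an accumulation point of $\Omega$. All $\omega$-derivatives of $\Phi_l$ vanish at $\omega_*$. Fix a nondegenerate compact interval $\mathcal I'\subset\mathcal I$. Since $\omega_*$ is irrational, there is $j_*$ such that, for $\omega$ near $\omega_*$, every orbit of the rotation of $\TT$ by $2\pi\omega$ enters $\mathcal I'$ at some time $1\le j\le j_*$. These returns involve only finitely many $l$. For such $l$, and for $\alpha,\alpha-\rho_l\in\mathcal I'$ and $\omega$ near $\omega_*$, Taylor's formula gives
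\begin{equation}\label{flat}
|\Phi_l(\alpha,\omega)|\le\inf_kC^{k+1}k!\,|\omega-\omega_*|^k\le Ce^{-c/|\omega-\omega_*|}.
\end{equation}

Take $\omega=m/n$ in lowest terms, with $|\omega-\omega_*|<n^{-2}$ and $n$ large. Let $\alpha\in\mathcal I'$, and split its $n$-periodic orbit into successive returns to $\mathcal I'$. Add the corresponding values of $\Phi_l$. The terms containing $B$ cancel, and \eqref{cocycle} and \eqref{flat} give
\[
|\pa_\alpha\Lambda_n(\alpha)|\le Cne^{-cn^2}.
\]
By \eqref{cocycle}, $\Lambda_n$ has period $2\pi/n$, so this bound holds for all $\alpha$. For large $n$ it contradicts Proposition \ref{P:floq}.
\end{proof}

\section{Regularity of the invariant manifolds: Proof of Theorem \ref{T:man}}\label{S:man}

\subsection{The fixed point argument}

We solve a more general problem. Replace $\theta+\nu s$ by any continuous $\Theta:(-\infty,0]\to\C^2$ with $|\Ip\Theta|\le1$. Replace $g$ by $\kappa(1-\mu f)$, where $\kappa,\mu\in\C$ and $|\kappa-1|+|\mu|\le\mu_1$. For $q=q^h+\xi$ the equations are
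\begin{equation}\label{fp}
\begin{aligned}
\xi''-\xi\cos q^h&=\mathcal N_1:=g(\Theta+\zeta e_1)\sin(q^h+\xi)-\sin q^h-\xi\cos q^h,\\
\zeta''&=\mathcal N_2:=g_\p(\Theta+\zeta e_1)\big(1-\cos(q^h+\xi)\big),
\end{aligned}
\end{equation}
with $\xi(0)=\zeta(0)=0$. We use the norms
\[
\|(\xi,\zeta)\|_\beta=\sup_{s\le0}\Big(e^{\beta|s|}(|\xi|+|\xi'|)+|\zeta|+|\zeta'|\Big).
\]
The homogeneous equation for $\xi$ has the solutions $\psi_1=\sech s$ and $\psi_2=\frac12(\sinh s+s\sech s)$, with Wronskian $1$. For $\beta\in[0.5,0.9]$, the solutions of \eqref{fp} of finite norm are the fixed points of
\[
\mathcal F(\xi,\zeta)(s)=\Big(\int_{-\infty}^0\psi_1(\min\{s,\sigma\})\psi_2(\max\{s,\sigma\})\,\mathcal N_1\,d\sigma,\ \int_{-\infty}^0\max\{s,\sigma\}\,\mathcal N_2\,d\sigma\Big).
\]
The first kernel and its $s$-derivative are $\OO(e^{-|s-\sigma|})$. On the ball $\|(\xi,\zeta)\|_\beta\le r\le1$ we have $\pa_\xi\mathcal N_1=\OO(\mu_1+r)$. The other three partial derivatives of $\mathcal N_1,\mathcal N_2$ are $\OO(\mu_1e^{-\beta|s|})$. So on this ball $\mathcal F$ has Lipschitz constant $C(\mu_1+r)$, both for $\|\cdot\|_\beta$ and for $\|\cdot\|_0$. Moreover $\|\mathcal F(0)\|_\beta\le C(|\kappa-1|+|\mu|)$.

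Fix $r$ small and then $\mu_1$ small. There is a unique fixed point with $\|(\xi,\zeta)\|_{0.5}\le r$, and it satisfies $\|(\xi,\zeta)\|_{0.9}\le C(|\kappa-1|+|\mu|)$. It is holomorphic in $\kappa$, in $\mu$ and in bounded variations of $\Theta$. Integrating $\mathcal N_2=\OO(\mu e^{1.8s})$ gives $\zeta_\infty$ and the estimate for $\zeta$.

Put $g^0=g(\Theta+\zeta_\infty e_1)$. Then $h:=q''-g^0q=\OO(e^{2.7s})$. The equation
\begin{equation}\label{volt}
k(s)=\int_{-\infty}^s\sinh(s-\sigma)\big((g^0-1)k+h\big)d\sigma
\end{equation}
is a contraction for the weights $e^{1.8|s|}$ and $e^{2.7|s|}$. Its solution has $|k|+|k'|\le Ce^{2.7s}$, and $y=q-k$ solves $y''=g^0y$.

For $\kappa=1$ and $\mu=0$ we have $y=4e^s$, $\zeta=0$ and $S=4$. Since the orbit is a critical point of the action with fixed endpoint,
\[
\pa_\mu S|_{\mu=0}=-\int_{-\infty}^02\sech^2s\,f(\theta+\nu s)\,ds.
\]
Also $\int_\R2\sech^2s\,e^{ixs}ds=M(x)$. Cauchy estimates in $\mu$ and $\theta$ now give items (1) and (4), the analyticity in $\theta$, and the bound for $\pa_\p\zeta_\infty$.

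For item (3), fix $\eta_0>0$ and take $\Theta=\theta+\eta_0(\omega,1)s$ and $\kappa=(\eta_0/\eta)^2$. For real $\eta$ near $\eta_0$, the functions $q(s/\sqrt\kappa)$ and $\zeta(s/\sqrt\kappa)$ solve the original problem with $\nu=\eta(\omega,1)$. They lie in its uniqueness ball, if $\mu_0$ is small. The action is multiplied by $\kappa^{-1/2}$, so it is analytic in $\eta$.

\subsection{Gevrey dependence on the frequency}

Let $\kappa=1$, and suppose that two functions $\Theta$ agree on $[-n,0]$. On the ball for $\beta=0.9$, the two maps $\mathcal F$ differ by $\OO(e^{-0.9n})$ in $\|\cdot\|_0$. Hence so do their fixed points, and so do the values of $\zeta_\infty$ and $S$. The resulting change in the forcing of \eqref{volt} is at most
\[
C\min\{e^{-0.9n},e^{2.7s}\}\le Ce^{-0.3n}e^{1.8s}.
\]
Thus each of the four quantities in item (2) changes by $\OO(e^{-0.3n})$.

Let $Z$ be one of these quantities, and let $Z_n$ be its value for $\Theta=\theta+\nu\max\{s,-n\}$. The function $Z_n$ is holomorphic and bounded for $|\Ip\theta|<\frac12$, $|\Ip\nu|<\frac1{2n}$ and $|\mu|<\mu_1$. On this domain $|Z_n-Z_{n-1}|\le Ce^{-0.3n}$, and $Z_n\to Z$ for real $\nu$. By Cauchy estimates, the derivatives of $Z$ of order $j$ are bounded by
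\[
C\sum_{n\ge1}j!\,(Cn)^je^{-0.3n}\le C_1^{j+1}j!^2.
\]
This proves item (2) and completes the proof of Theorem \ref{T:man}.\qed

\section{Continuation to the singularities: Proof of Theorem \ref{T:split}}\label{S:split}

Fix real $\nu$ and $\theta=(\p,t)$. Put
\[
\delta=\frac1{1+|\nu_1|},\qquad \Gamma=\{z\in i\R:\ |z|\le\pi/2-\delta\}.
\]
For $z\in\Gamma$ we solve \eqref{fp} with $\kappa=1$ and $\Theta=\theta+\nu s$, replacing $q^h(s)$ by $Q(s)=q^h(s+z)$. Let $d(s)=\min\{1,|s|+\pi/2-|z|\}\ge\delta$. Then $|\cosh(s+z)|$ is comparable to $d(s)e^{|s|}$. We use the norm
\[
\|(\xi,\zeta)\|=\sup_{s\le0}\Big(e^{|s|/2}(|\xi|+d|\xi'|)+|\zeta|+d|\zeta'|\Big).
\]
The constants in the following estimates are independent of $\nu$, $\theta$ and $z$.

Let $\|(\xi,\zeta)\|\le r\le1$. By \eqref{sep}, $|\mathcal N_1|\le C(\mu+r^2)d^{-2}e^{-|s|/2}$. The first component of $\mathcal F$ is now
\[
\mathcal F_1(s)=-\sech(s+z)\int_s^0\cosh^2(\sigma+z)\int_{-\infty}^\sigma\sech(\sigma_1+z)\,\mathcal N_1(\sigma_1)\,d\sigma_1\,d\sigma.
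\]
The inner integral is at most $C(\mu+r^2)d(\sigma)^{-2}e^{-3|\sigma|/2}$. The outer one is then at most $C(\mu+r^2)d(s)e^{|s|/2}$. Hence
\[
|\mathcal F_1|+d|\mathcal F_1'|\le C(\mu+r^2)e^{-|s|/2}.
\]

For the second component put $w=1-\cos(Q+\xi)$. Then
\[
\mathcal F_2'(s)=\mu\int_{-\infty}^sw\sin(\p+\nu_1\sigma+\zeta)\,d\sigma,
\]
and
\[
|we^{\pm i\zeta}|\le Cd^{-2}e^{-|s|},\qquad |(we^{\pm i\zeta})'|\le Cd^{-3}e^{-|s|}.
\]
If $|\nu_1|\ge1$, integrating $e^{\pm i\nu_1\sigma}$ by parts gives $|\mathcal F_2'|\le C\mu\delta d^{-2}e^{-|s|}$. If $|\nu_1|<1$ the same bound is immediate, because $d\ge\delta\ge\frac12$. Since $\int_{-\infty}^0d^{-2}e^{-|s|}ds\le C/\delta$, we get $|\mathcal F_2|+d|\mathcal F_2'|\le C\mu$.

So the holomorphic map $\mathcal F$ sends each ball of radius $r\le1$ into the ball of radius $C(\mu+r^2)$. By Cauchy estimates it is a contraction on a ball of small absolute radius, if $\mu_0$ is small. Its fixed point has norm $\OO(\mu)$. By the implicit function theorem, the fixed point extends holomorphically in $z$ to a neighborhood of $\Gamma$. On $\Gamma$, the function $P(z,\theta)=\zeta'(0)$ satisfies
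\[
P(z,\theta)=\mu\int_{-\infty}^02\sech^2(s+z)\sin(\p+\nu_1s)\,ds+\OO(\mu^2/\delta).
\]
Combining two such integrals and shifting the contour, we obtain
\begin{equation}\label{stokes}
P(z,\theta)-P(-z,-\theta)=\mu M(\nu_1)\sin(\p-\nu_1z)+\OO(\mu^2/\delta),\qquad z\in\Gamma.
\end{equation}

Suppose that $\Sigma$ is constant. Then every orbit of Theorem \ref{T:man} continues, past $q=\pi$, as a stable half-orbit. For small real $z$, the solution with data $(z,\theta)$ crosses $q=\pi$ at a time $\OO(z)$. After shifting time it lies in the uniqueness ball of Section \ref{S:man}, so it is part of one of these homoclinic orbits.

Reflect the part $s\ge0$ of that orbit by $(q,\theta,s)\mapsto(2\pi-q,-\theta,-s)$. The result solves the problem with data $(-z,-\theta)$ and has norm $\OO(\mu+|z|)$. By uniqueness, $P(z,\theta)=P(-z,-\theta)$ for small real $z$. By analytic continuation this equality holds on all of $\Gamma$.

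Now take $\p=\pi/2$ and $z=i(\pi/2-\delta)$. The main term in \eqref{stokes} is
\[
\mu M(\nu_1)\cosh\big(\nu_1(\pi/2-\delta)\big)\ge c\mu(1+|\nu_1|)=c\mu/\delta.
\]
For small $\mu_0$ it exceeds the error, which is a contradiction.\qed

\section{Long passages near the tori: Proof of Theorem \ref{T:glue}}\label{S:glue}

\subsection{The boundary value problem}

In this section $d(s)=\min\{s-s^-,s^+-s\}$ and $Q(s)=q^h(s-s^+)-q^h(s^--s)$. We have
\[
Q''-\sin Q=\OO(e^{-T}),\qquad Q(s^\pm)=\pm\pi+\OO(e^{-T}),\qquad \cos Q=1-2\sech^2d+\OO(e^{-T/2}).
\]
Let $\mathcal L=\pa_s^2-1+2\sech^2d$. The solution of $\mathcal L\psi=0$ with Cauchy data $(0,1)$ at $s^-$ equals $\psi_2(s-s^-)$ up to $s_*$. Together with its derivative it is $\OO(e^{s-s^-})$ on $[s^-,s^+]$, because $\int\sech^2d\le2$. Its Wronskian with its mirror image has modulus $2\psi_2(T/2)\psi_2'(T/2)\ge ce^T$. So the Dirichlet Green function of $\mathcal L$ and its $s$-derivative are $\OO(e^{-|s-\sigma|})$. For $\pa_s^2$ they are $\OO(1+d(\sigma))$.

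Write $q=Q+\xi$, and write $\p$ as the affine interpolation of $\p^\pm$ plus $\zeta$. With these Green functions, the estimates of Section \ref{S:man} give a contraction on the ball $\sup(e^{0.9d}|\xi|+|\zeta|)\le r$, for $r,\mu_0$ small and $T_0$ large. Its fixed point satisfies
\[
|\xi|+|\xi'|\le C(\mu+e^{-T/2})e^{-0.9d}.
\]
In particular $q'(s^\pm)>0$. The derivative of the fixed point map has norm less than one, so the linearized Dirichlet problem has trivial kernel. Smooth dependence follows from the implicit function theorem applied to the flow, and equivariance follows from uniqueness. Call this solution $x$.

\subsection{Comparison with the invariant manifolds}

Let $x^s=x^s(\cdot;\theta^-)$, $x^u=x^u(\cdot;\theta^+)$, $x^0=(0,\alpha^s(\theta^-)+\nu_1s)$ and $\mathbf e=(0,1)$. Put
\[
v^s=x^s-x^0,\qquad v^u=x^u-x^0-\Delta\mathbf e,\qquad \tilde x=x^0+v^s+v^u+\frac{s-s^-}T\Delta\mathbf e.
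\]
By Theorem \ref{T:man}(1), the $q$ and $\p$ components of $v^s$ decay away from $s^-$ at rates $0.9$ and $1.8$. The same holds for $v^u$ away from $s^+$. So $\tilde x$ satisfies the boundary conditions up to $\OO(e^{-0.9T})$.

The functions $\sin q$ and $1-\cos q$ are additive on $q^s+q^u$ up to $\OO(|q^sq^u|)=\OO(e^{-0.9T})$. Moreover $\tilde\p-\p^s=v^u_\p+\Delta(s-s^-)/T$, and symmetrically for $\tilde\p-\p^u$. It follows that
\[
|\tilde x''-\nabla V(\tilde x)|\le\varrho(s):=C\big(e^{-0.9T}+\mu|\Delta|T^{-1}e^{-0.8d}\big).
\]
From now on let $(\xi,\zeta)=x-\tilde x$. Then
\begin{align*}
|\mathcal L\xi|&\le C(\mu+e^{-T/2})|\xi|+C\mu e^{-0.9d}|\zeta|+\varrho,\\
|\zeta''|&\le C\mu e^{-0.9d}(|\xi|+|\zeta|)+\varrho.
\end{align*}
Applying the Green functions and absorbing the small terms gives, with an absolute constant,
\begin{equation}\label{err1}
\|x-\tilde x\|_{C^1}\le C\big(\mu|\Delta|/T+e^{-0.85T}\big).
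\end{equation}
Insert this bound for $\zeta$ into the first inequality. The Green operator of $\mathcal L$ is uniformly bounded for all weights with logarithmic derivative at most $0.8$ in modulus. Therefore
\begin{equation}\label{err2}
|\xi|+|\xi'|\le C\big(|\Delta|e^{-0.8d}+e^{-0.85T}\big).
\end{equation}

The differential of $A$ is the difference of the values of $\p'd\p-E\,ds$ at the two ends. By \eqref{err1}, the endpoint velocities of $x$ differ from those of $x^s$ and $x^u$ by $\OO(|\Delta|/T+e^{-0.85T})$. Together with \eqref{var}, this proves item (1).

\subsection{The action}

Let $|\Delta|\le1$. The bounds for $W$ follow from $y(0)=4+\OO(\mu)$ in Theorem \ref{T:man} and the bounds for the logarithmic derivatives.

Put $L(x)=\frac12|x'-\nu_1\mathbf e|^2+V$, so that $\int L(x)\,ds=A-\ell(\theta^+-\theta^-)$. For two solutions $x,\bar x$ with difference $h=x-\bar x$, the trapezoidal rule for $V$ gives
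\begin{equation}\label{trap}
L(x)-L(\bar x)=\tfrac12\big((x'+\bar x'-2\nu_1\mathbf e)\cdot h\big)'+\OO\big((|q|+|\bar q|)|h|^3+\mu h_q^2|h_\p|\big).
\end{equation}
Apply this on $[s^-,s_*]$ with $\bar x=x^s$. There $h(s^-)=0$ and $|q|+|\bar q|\le Ce^{-0.9d}$. By \eqref{err1},
\[
|h_q|\le C\big(|\Delta|/T+e^{-0.45T}\big),\qquad |h_\p|\le C\big(|\Delta|(1+d)/T+e^{-0.85T}\big).
\]
The error in \eqref{trap} therefore integrates to $\OO(\mathcal E)$, where
\[
\mathcal E=(\mu+T^{-2})\Delta^2/T+|\Delta|e^{-0.85T}+e^{-1.3T}.
\]
Applying \eqref{trap} to $x^s$ and $x^0$ gives $\int_{s_*}^\infty L(x^s)\,ds=-\frac12(v^s)'\cdot v^s(s_*)+\OO(\mathcal E)$.

Put $w=x-x^0$ and $\bar w=w-\Delta\mathbf e$. Combining the two computations, and arguing in the same way on $[s_*,s^+]$, we get
\begin{align*}
\int_{s^-}^{s_*}L(x)\,ds&=S(-\theta^-)+\tfrac12\big(w'\cdot w+(v^s)'\cdot w-v^s\cdot w'\big)(s_*)+\OO(\mathcal E),\\
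\int_{s_*}^{s^+}L(x)\,ds&=S(\theta^+)-\tfrac12\big(w'\cdot\bar w+(v^u)'\cdot\bar w-v^u\cdot w'\big)(s_*)+\OO(\mathcal E).
\end{align*}
Add these identities. By \eqref{err1}, the first terms in the brackets give $\frac12\Delta w_\p'(s_*)=\Delta^2/(2T)+\OO(\mathcal E)$. The $\p$ components of the other terms are $\OO(\mathcal E)$.

In the $q$ components we have $w_q=q^s+q^u+\xi$. By \eqref{err2}, $\xi$ contributes $\OO(\mathcal E)$. What remains is $(q^s)'q^u-q^s(q^u)'$ at $s_*$, which equals $W+\OO(e^{-1.8T})$ by Theorem \ref{T:man}(1). Hence
\[
R=W+\frac{\Delta^2}{2T}+\OO(\mathcal E),
\]
with an absolute constant. Since $|\Delta|e^{-0.85T}\le\Delta^2T^{-2}+T^2e^{-1.7T}$, item (2) follows for small $\mu_0$ and large $T$.\qed

\section{Construction of the drifting orbits: Proof of Theorem \ref{T:main}(1)}\label{S:shadow}

Fix $\e$ and $\mu$, and indicate the dependence on $\omega$ by a subscript. Define
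\[
F_{\omega,\bar\omega}=S_\omega(\theta^-)+\ell_\omega(\theta^-)+A(\theta^-,\theta^+)+S_{\bar\omega}(-\theta^+)-\ell_{\bar\omega}(\theta^+).
\]
We also allow the one-bump version, in which $\theta^-=\theta^+$ and $A$ is omitted. For $\bar\omega=\omega$ the two versions are $\Sigma^{(2)}$ and $\Sigma$. A simultaneous translation by $2\pi\Z^2$ changes $F_{\omega,\bar\omega}$ by a constant.

\medskip
\noindent{\bf Blocks.} Let $\omega_*\in J$. For one of the two versions there is a set $U\times U'$, with coordinates $(u,v)$, on whose closure
\[
F_{\omega_*,\omega_*}=G(u)-G'(v).
\]
Here $U$ and $U'$ are bounded open sets with smooth boundary, and the gradients of the functions $G$ and $G'$ point strictly outwards on $\pa U$ and $\pa U'$. One of the factors may be absent. Indeed, if $D\ne0$ this is the Morse lemma. Otherwise there is a well, and we take in it the sublevel set of a regular value between the two minima in Definition \ref{D:block}.

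We call $U\times U'$ a block. The boundary inequalities persist under perturbations whose gradient is smaller than some tolerance. For $\omega,\bar\omega$ in an interval around $\omega_*$, the gradient of $F_{\omega,\bar\omega}-F_{\omega_*,\omega_*}$ on the block is less than half of that tolerance.

\medskip
\noindent{\bf Chains.} By compactness there are frequencies $\omega_0=\omega_-,\omega_1,\dots,\omega_n=\omega_+$ such that each pair $\omega_{j-1},\omega_j$ lies in one of these intervals. Let $U_j\times U_j'$ be the corresponding block, translated by $2\pi l^j$, with variables $\theta_j^\pm$. We choose
\[
l^{j+1}-l^j=(\lfloor\omega_jN_j\rfloor,N_j),
\]
where the $N_j$ are large integers. Consider
\[
\mathcal A=\sum_{j=1}^nF_{\omega_{j-1},\omega_j}(\theta_j^-,\theta_j^+)+\sum_{j=1}^{n-1}R_{\omega_j}(\theta_j^+,\theta_{j+1}^-).
\]
By the definition of $R$, this is the sum of $S_{\omega_0}(\theta_1^-)+\ell_{\omega_0}(\theta_1^-)$, of the actions $A$ between consecutive points, and of $S_{\omega_n}(-\theta_n^+)-\ell_{\omega_n}(\theta_n^+)$. At a critical point of $\mathcal A$, the values of $\p'$ and $E$, and hence of $q'$, match at every junction. So a critical point gives an orbit from $\mathcal T_{\omega_-}$ to $\mathcal T_{\omega_+}$.

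In $R_{\omega_j}$ the mismatch $\Delta$ stays bounded as $N_j\to\infty$. By Theorem \ref{T:glue}(1), we can choose $N_j$ so that $\nabla R_{\omega_j}$ is less than a quarter of the tolerance of each adjacent block. Take the flow of $-\nabla\mathcal A$ in the coordinates $(u_j,v_j)$. It strictly enters the product of the blocks through the faces $u_j\in\pa U_j$, and strictly leaves it through the faces $v_j\in\pa U_j'$.

Suppose that the closed product contains no critical point. Then $\mathcal A$ decreases at a definite rate, so every trajectory leaves. This is already impossible if there are no variables $v_j$. Otherwise put $\mathbf U'=\prod U_j'$, fix the initial $u$, and send each initial $v$ to the $v$ component of its exit point. By transversality this is a continuous retraction of $\overline{\mathbf U'}$ onto $\pa\mathbf U'$. The Brouwer degree forbids such a retraction for any bounded open set. This proves statement (1) of Theorem \ref{T:1} for $\omega_\pm\in J$.

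\medskip
\noindent{\bf Itineraries.} Given $(I_k)$, form a chain $(\omega_j)_{j\in\Z}$ which contains it as a subsequence. The choice of $N_j$ involves only two blocks, so it can be made once for all finite subchains. A diagonal limit of their critical points satisfies all the matching conditions, and so defines a complete orbit. Between the blocks $j$ and $j+1$, the mean value of $I=d\p/dt$ is $\omega_j+\OO(1/N_j)$. Choosing the $N_j$ large enough gives statement (2).\qed

\section{Rigidity of blocking tori: Proof of Proposition \ref{P:rigid}}\label{S:rigid}

\subsection{The minimal homoclinic orbits}

By Theorem \ref{T:split}, $\Sigma$ has a regular value $c_0$ strictly between its minimum $\Sigma_0$ and its maximum. No component of $\{\Sigma=c_0\}\subset\TT^2$ is contractible, since it would bound a well of $\Sigma$ or of $-\Sigma$. These components therefore cut $\TT^2$ into annuli.

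Let $N\subset\R^2$ be the closure of a lift of an annulus which contains a minimum point. Then $\Sigma=c_0$ on $\pa N$. The strip $N$ is invariant under a translation $2\pi l^0$, $l^0\in\Z^2\setminus\{0\}$, with compact quotient. Since $\omega$ is irrational, we may assume that $\rho:=\rho_{l^0}>0$. By \eqref{transl}, $\alpha^u$ and $\alpha^s$ are proper on $N$.

Let $K=N\cap\{\Sigma=\Sigma_0\}$. If some $\alpha_0$ were missing from $\alpha^u(K)$, then $\operatorname{int}N\cap\{\alpha_0<\alpha^u<\alpha_0+\rho\}$ would be a well of $\Sigma$. So $\alpha^u(K)=\R$, and likewise $\alpha^s(K)=\R$.

Let $X^s(\theta)$ be the logarithm of the Wronskian $y^sy_\alpha'-(y^s)'y_\alpha$, where $y^s=y^s(\cdot;\theta)$ and $\alpha=\alpha^s(\theta)$. If $\Delta=0$, then $\log W=X^s(\theta^-)+X(\theta^+)$. In general, the coefficients of the Hill equations for $y^s$ and $y^u$ differ by $\OO(\Delta)$, so their Wronskian has logarithmic derivative $\OO(\Delta)$. Comparing its values at $0$ and $s_*$ gives, for $\theta^-$ in a bounded set,
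\begin{equation}\label{logW}
\log W=X^s(\theta^-)+X(\theta^+)+\OO(T|\Delta|).
\end{equation}

Define
\begin{align*}
a(\alpha)&=\min\{X^s(\theta):\ \theta\in K,\ \alpha^s(\theta)=\alpha\},\\
b_l(\alpha)&=\min\{X(\theta):\ \theta\in K+2\pi l,\ \alpha^u(\theta)=\alpha\},
\end{align*}
and $b=b_0$. This $b$ satisfies item (1). By \eqref{transl},
\begin{equation}\label{bl}
b_{l+k}(\alpha)=b_l(\alpha-\rho_k)-\Lambda_{k_2}(\alpha),\qquad l,k\in\Z^2.
\end{equation}
Each sum $a+b_l$ has period $\rho$, because $W$ is invariant under simultaneous translations.

The function $b$ is finite and lower semicontinuous, so its points of continuity form a residual set. Let $\mathcal R$ be the intersection of the translates of this set by all the $\rho_l$. Every $b_l$ is continuous at each point of $\mathcal R$, which gives item (2).

\subsection{Two-bump orbits}

Choose $k^n\in\Z^2$ with $k_2^n\to+\infty$ and $\rho_{k^n}\to0$. Fix $l\in\Z^2$ and $\alpha_0,\alpha_1\in\mathcal R$, and put $Y_n=a+b_{l+k^n}$. By \eqref{bl} and continuity,
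\begin{equation}\label{Yn}
Y_n(\alpha_i)=a(\alpha_i)+b_l(\alpha_i)-\Lambda_{k_2^n}(\alpha_i)+o(1),\qquad i=0,1.
\end{equation}
We claim that
\begin{equation}\label{claim}
\limsup_{n\to\infty}\big(Y_n(\alpha_0)-Y_n(\alpha_1)\big)\le0.
\end{equation}
By periodicity, this is trivial if $\alpha_1-\alpha_0\in\rho\Z$. Otherwise let $\bar\alpha_1\in(\alpha_0,\alpha_0+\rho)$ be congruent to $\alpha_1$ modulo $\rho$, and consider the open set
\[
U_n=\big\{\theta^-\in\operatorname{int}N,\ \ \theta^+\in\operatorname{int}N+2\pi(l+k^n),\ \ \alpha_0<\alpha^s(\theta^-)<\alpha_0+\rho,\ \ |\Delta|<1\big\}.
\]
On $U_n$, the points $\theta^-$ and $\hat\theta=\theta^+-2\pi k^n$ stay in a bounded set independent of $n$. In particular $T=2\pi k_2^n/\eta+\OO(1)$.

The pair which realizes $a(\bar\alpha_1)$ and $b_{l+k^n}(\bar\alpha_1)$ belongs to $U_n$ and has $\Delta=0$. By Theorem \ref{T:glue}(2), at this pair
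\[
\Sigma^{(2)}=2\Sigma_0+(1+o(1))e^{Y_n(\alpha_1)},\qquad e^{Y_n(\alpha_1)}=\OO(e^{-0.9T}).
\]
Since $U_n$ is not a well, some point of $\pa U_n$ has no larger value of $\Sigma^{(2)}$. At that point, Theorem \ref{T:glue}(2) gives
\begin{equation}\label{bdry}
\big(\Sigma(\theta^-)-\Sigma_0\big)+\big(\Sigma(\hat\theta)-\Sigma_0\big)+\frac{\Delta^2}{4T}+(1-o(1))W\le(1+o(1))e^{Y_n(\alpha_1)}.
\end{equation}
All terms on the left are nonnegative. Hence $T\Delta\to0$, and both values of $\Sigma$ tend to $\Sigma_0<c_0$. For large $n$, the point must therefore lie on one of the faces $\alpha^s(\theta^-)=\alpha_0$ or $\alpha^s(\theta^-)=\alpha_0+\rho$. After a simultaneous translation by $-2\pi l^0$ if necessary, it lies on the first.

Every limit point of $\theta^-$ is then in $K\cap\{\alpha^s=\alpha_0\}$, and every limit point of $\hat\theta$ is in $(K+2\pi l)\cap\{\alpha^u=\alpha_0\}$. By \eqref{cocycle}, $\Lambda_{k_2^n}$ has Lipschitz constant $\OO(T)$. Using \eqref{logW}, \eqref{transl} and \eqref{Yn}, we find
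\begin{align*}
\log W&=X^s(\theta^-)+X(\hat\theta)-\Lambda_{k_2^n}(\alpha_0+\Delta)+o(1)\\
&\ge a(\alpha_0)+b_l(\alpha_0)-\Lambda_{k_2^n}(\alpha_0)-o(1)=Y_n(\alpha_0)-o(1).
\end{align*}
Together with \eqref{bdry}, this proves \eqref{claim}.

Exchanging $\alpha_0$ and $\alpha_1$ and using \eqref{Yn}, we conclude that
\[
(a+b_l)(\alpha_0)-(a+b_l)(\alpha_1)=\lim_{n\to\infty}\big(\Lambda_{k_2^n}(\alpha_0)-\Lambda_{k_2^n}(\alpha_1)\big).
\]
The right side does not depend on $l$. So $b_l-b$ is constant on $\mathcal R$. By \eqref{bl}, this is item (3).\qed

\section{The resonant obstruction: Proof of Proposition \ref{P:floq}}\label{S:floq}

For $\omega=m/n$, the coefficient of \eqref{hill} has period $T=2\pi n/\eta$. Let $\gamma^u$ and $-\gamma^s$ be the logarithmic derivatives of the solutions which decay at $-\infty$ and at $+\infty$. They are $T$-periodic, and $\Lambda_n=\int_0^T\gamma^uds$.

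The Green function of $-\pa_s^2+1-\mu f$ on $\R$ has the diagonal $\mathcal G=1/(\gamma^u+\gamma^s)$, which satisfies $\mathcal G'=(\gamma^u-\gamma^s)\mathcal G$. Differentiating the Riccati equation in $\mu$ gives $(\mathcal G\pa_\mu\gamma^u)'=-\pa_\mu\gamma^u-f\mathcal G$. Hence
\[
\pa_\mu\Lambda_n=-\int_0^Tf\mathcal G\,ds,\qquad \Lambda_n|_{\mu=0}=T.
\]

Expand the Green function in its Neumann series, and write $f=\frac12\sum e^{ik\cdot\theta}$, summed over the four unit vectors $k\in\Z^2$. The operator $(1-\pa_s^2)^{-1}$ has symbol $(1+\xi^2)^{-1}$. Integration in $s$ and in $\mu$ gives
\begin{equation}\label{paths}
\Lambda_n(\alpha)=T-T\sum_{N\ge1}\frac1N\Big(\frac\mu2\Big)^N\sum_{k^0,\dots,k^N}e^{ik_1^N\alpha}\int_\R\prod_{j=0}^{N-1}\frac1{1+(\xi+k^j\cdot\nu)^2}\,\frac{d\xi}{2\pi}.
\end{equation}
The inner sum runs over the nearest-neighbor paths in $\Z^2$ with $k^0=0$ and $k^N\cdot\nu=0$. There are at most $4^N$ of them and each integral is at most $\frac12$, so the series converges absolutely for $\mu<\frac12$.

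Since $\mu>0$, all paths contribute with the same sign. Thus any single path ending at $(n,-m)$ bounds from below the modulus of the coefficient of $e^{in\alpha}$. Take a staircase which follows the segment from $0$ to $(n,-m)$. It has $N=n+|m|$ steps and satisfies $|k^j\cdot\nu|\le\eta(1+|\omega|)$ for all $j$. Restricting its integral in \eqref{paths} to $|\xi|\le1$, we obtain
\[
\sup_\alpha|\pa_\alpha\Lambda_n|\ge\frac{nT}{\pi N}\left(\frac{\mu/2}{1+\big(1+\eta(1+|\omega|)\big)^2}\right)^{N}.
\]
As $N=n(1+|\omega|)$, the right side is at least $e^{-Cn}$ on compact sets of parameters.\qed

\end{document}
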